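\documentclass[12pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title{De Giorgi's conjecture for anisotropic nonlocal phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove De Giorgi's conjecture in $\R^3$ for $Lu=f(u)$, where $L$ is any translation invariant, uniformly elliptic integro-differential operator of order $s\in(0,1)$. The kernel is only required to be even and measurable, the nonlinearity $f\in C^2$ is arbitrary, and no limits at infinity are prescribed.

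For bistable $f$, and for $s$ close to $1$ in terms of the ellipticity ratio alone, we also show that stable solutions in $\R^3$ are $1$D and that the conjecture holds in $\R^4$. For kernels given by the norm of a convex body, the threshold for $s$ does not depend on the body.

The proofs use no extension problem, no monotonicity formula and no improvement of flatness. They rest on a hole-filling argument for the negative part of a directional derivative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Phase transitions with anisotropic long range interactions}
We study bounded critical points of the energy
\[
\frac14\iint_{\R^n\times\R^n}|v(x)-v(y)|^2\,\KK(x-y)\,dx\,dy+\int_{\R^n}W(v)\,dx,
\]
where $\KK$ is even and comparable to $|y|^{-n-s}$, with $s\in(0,1)$. Writing $f=-W'$, they solve
\begin{equation}\label{EQ}
Lu=f(u)\quad\text{in }\R^n,\qquad\text{where}\quad Lu(x):=\int_{\R^n}\big(u(x)-u(x+y)\big)\KK(y)\,dy .
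\end{equation}
The model case, studied by Dipierro, Serra and Valdinoci \cite{DSV}, is
\begin{equation}\label{convex}
\KK(y)=\|y\|_K^{-n-s},
\end{equation}
where $\|\cdot\|_K$ is the norm whose unit ball is a symmetric convex body $K$. If $K$ is a ball, then $L$ is a multiple of $(-\Delta)^{s/2}$. Because $s<1$, the interfaces remain nonlocal at large scales. They are governed by the fractional perimeters of \cite{CRS,Lu}.

\subsection{De Giorgi's conjecture and the role of isotropy}
A function is \emph{$1$D} if it depends on a single Euclidean variable. De Giorgi conjectured that, for $n\le8$, bounded solutions of $-\Delta u=u-u^3$ with $\partial_nu>0$ are $1$D. This was proved for $n=2$ in \cite{GG}, for $n=3$ in \cite{AC,AAC}, and for $n\le 8$ in \cite{Sa} assuming that $u\to\pm1$ as $x_n\to\pm\infty$. The assumption on the limits was recently removed for $n=4$ in \cite{LLW,CFF} and for $n\le8$ in \cite{OAI}.

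For the fractional Laplacian of order $s\in(0,1)$ and a double-well potential, the conjecture is known for $n=2$ \cite{CS,SiV} and for $n=3$ \cite{DSV,DFV}. In higher dimensions it reduces to the flatness of nonlocal minimal cones \cite{DSV,CCS2}. Stable cones are flat in $\R^3$ for $s$ near $1$ \cite{CCS1} and for $s$ near $0$ \cite{Ts}, and they are flat up to dimension $7$ for $s$ near $1$ \cite{DSTV}. For small $s$ there is a singular minimizing cone in $\R^7$ \cite{Pa}.

Every one of these nonlocal symmetry results with $n\ge3$ uses isotropy in an essential way. The extension problem for $(-\Delta)^{s/2}$ gives a monotonicity formula, and it is this formula that makes blow-downs conical. No such formula is known for \eqref{convex}. Thus, although \cite{DSV} shows that asymptotically flat solutions are $1$D for every $C^{1,1}$ body $K$, its applications to De Giorgi's conjecture concern only the case of a ball. To our knowledge, for general kernels of order $s<1$ symmetry has so far been established only in the plane; see \cite{CSV,Bu}, and also \cite{HRSV} for kernels of finite range.

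For local anisotropic perimeters, entire minimal graphs are flat in $\R^3$ and $\R^4$ \cite{Si}, but not in $\R^5$ \cite{MY}. Dimensions $3$ and $4$ are therefore the natural ones in which to look for symmetry without assuming that the anisotropy is small. These are the dimensions treated here.

\subsection{Assumptions on $L$ and $f$}
Throughout, $n\ge2$ and $s\in(0,1)$. The kernel is measurable and satisfies, for some $\lambda>0$ and $\Lambda\ge1$,
\begin{equation}\tag{H1}\label{H1}
\KK(-y)=\KK(y)\qquad\text{and}\qquad \lambda|y|^{-n-s}\le \KK(y)\le\Lambda\lambda|y|^{-n-s}.
\end{equation}
We always take $f\in C^2(\R)$. In some statements $f$ is also \emph{bistable}, meaning that
\begin{equation}\tag{H2}\label{H2}
f(\pm1)=0,\qquad f'(\pm1)<0,\qquad f'>0\ \text{ at every zero of $f$ in }(-1,1).
\end{equation}
An example is $f(u)=u-u^3$.

We use the following standard estimates in $\R^n$; see \cite{DK} and \cite[Chapter 2]{FR}. For $\alpha\in(0,s)$,
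\begin{equation}\label{holder}
\|u\|_{C^\alpha}\le C\big(\|u\|_{L^\infty}+\|Lu\|_{L^\infty}\big),
\end{equation}
where $C$ depends only on $n,s,\lambda,\Lambda,\alpha$. Moreover, if $u$ is bounded and $Lu\in C^\beta$, then $u\in C^{\beta+s}$, provided that $\beta$ and $\beta+s$ are not integers. By bootstrapping, a bounded solution of \eqref{EQ} has a bounded Lipschitz gradient. In particular
\begin{equation}\label{lin}
L\partial_eu=f'(u)\,\partial_eu\qquad\text{for every }e\in\R^n,
\end{equation}
with absolutely convergent integrals. A solution is \emph{stable} if
\begin{equation}\label{stable}
\int_{\R^n} f'(u)\varphi^2\,dx\le\frac12\iint\big(\varphi(x)-\varphi(y)\big)^2\KK(x-y)\,dx\,dy
\end{equation}
for all compactly supported Lipschitz functions $\varphi$.

\subsection{Main results}
Our first result holds for all orders, all kernels and all nonlinearities.

\begin{theorem}[De Giorgi's conjecture in $\R^3$]\label{T1}
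Let $s\in(0,1)$, let $L$ satisfy \eqref{H1} and let $f\in C^2(\R)$. Let $u$ be a bounded solution of $Lu=f(u)$ in $\R^3$ with $\partial_3u>0$.

Then $u$ is $1$D.
\end{theorem}

When $s$ is close to $1$ we gain one dimension, however strong the anisotropy is.

\begin{theorem}[Stable solutions in $\R^3$]\label{T2}
There is an absolute constant $c_0>0$ with the following property. Assume \eqref{H1}, \eqref{H2} and
\begin{equation}\label{small}
\Lambda^2(1-s)\le c_0 .
\end{equation}
Then every stable solution $u:\R^3\to[-1,1]$ of $Lu=f(u)$ is $1$D.
\end{theorem}

\begin{theorem}[De Giorgi's conjecture in $\R^4$]\label{T3}
Assume \eqref{H1}, \eqref{H2} and \eqref{small}. Then every solution $u:\R^4\to[-1,1]$ of $Lu=f(u)$ with $\partial_4u>0$ is $1$D.
\end{theorem}

For the kernels \eqref{convex}, the threshold is the same for all convex bodies, smooth or not.

\begin{corollary}\label{C4}
There is an absolute constant $s_*<1$ such that the conclusions of Theorems \ref{T2} and \ref{T3} hold for every $s\in[s_*,1)$, every bistable $f$ and every kernel of the form \eqref{convex}.
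\end{corollary}

Theorems \ref{T1} and \ref{T3} are the lowest dimensional cases of the next statement, which is the one we prove.

\begin{theorem}[Several monotone directions]\label{T5}
Assume \eqref{H1}. Let $u$ be a bounded solution of \eqref{EQ} with $\partial_{e}u>0$ for $k\ge1$ linearly independent vectors $e$. Then $u$ is $1$D in each of the following cases:
\begin{itemize}
\item[(i)] $k=n-2$;
\item[(ii)] $k=n-3$, $|u|\le1$, and \eqref{H2} and \eqref{small} hold.
\end{itemize}
\end{theorem}

We stress what is not achieved here. The critical dimension for the fractional Allen--Cahn equation $(-\Delta)^{s/2}u=u-u^3$, as a function of $s$, is not determined, and for that equation we obtain no new dimension. We also do not discuss whether \eqref{small} is necessary.

\subsection{Overview of the proofs and organization of the paper}
For a direction $e$, consider the interaction $\FF_e(B_r)$ between the positive and negative parts of $\partial_eu$ in $B_r$. It vanishes for all $r$ exactly when $\partial_eu$ has a sign. Stability gives $\FF_e(B_r)\le Cr^{n-2-s}$. The idea of bounding such an interaction is due to Savin and Valdinoci \cite{SV}. It was developed into $BV$ estimates in \cite{CSV,FS,GL,CCS2}, and Lemma \ref{BV} below is a version of those estimates for rough kernels.

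We use a one-sided form of the stability inequality, in which the error term involves only the \emph{negative} part of $\partial_eu$. If the positive part has definite mass in $B_r$, this error is in turn controlled by $\FF_e(B_r)$. The outcome is a hole-filling inequality in the spirit of Widman \cite{Wi}, which forces $\FF_e$ to grow. Since $\FF_e(B_r)$ is nondecreasing in $r$, the growth is needed only on a set of scales of positive density. The interface is therefore free to rotate or change shape between scales, and cones never appear.

Section \ref{S2} introduces a class $\SC_n$ of $BV$ functions that contains all stable solutions with $|u|\le1$ and is closed under blow-downs. Section \ref{S3} gives lower bounds on the size of the interface. Section \ref{S4} contains the hole-filling argument and a dimension reduction, which replaces De Giorgi's cone-splitting argument (see \cite{FV} for its isotropic nonlocal version). Theorem \ref{T1} is proved in Section \ref{S5}.

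The remaining results are proved in Section \ref{S6}. There a logarithmic cutoff shows that a nonzero $\FF_e$ grows with exponent at least $c\sqrt{(1-s)/\Lambda}$, for a suitable $e$. In $\R^3$ the upper bound allows only the exponent $1-s$, which is smaller when $s$ is close to $1$.

\subsection*{Notation}
\begin{itemize}
\item $B_r=B_r(0)$, and $(v)_B$ is the mean of $v$ over $B$.
\item For $v\in BV_{\rm loc}(\R^n)$ and $e\in\R^n$, we write $\partial_ev=\mu_e^+-\mu_e^-$ for the Jordan decomposition. Note that $\mu_e^-=\mu^+_{-e}$.
\item $v$ is \emph{planar} if $v(x)=\bar v(\omega\cdot x)$ with $\omega\in S^{n-1}$ and $\bar v$ nondecreasing. Constants are planar.
\item A \emph{blow-down} of $v$ is an $L^1_{\rm loc}$ limit of $v(x_m+R_m\,\cdot)$ with $R_m\to\infty$. The centers $x_m$ are arbitrary.
\item The \emph{upper density} of $A\subset\mathbb N$ is $\limsup_{N\to\infty}\#(A\cap[1,N])/N$.
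\item Unless otherwise stated, $C$ depends only on $n$, $s$ and $\Lambda$.
\end{itemize}

\section{A one-sided stability inequality and its consequences}\label{S2}

\subsection{The class $\SC_n$}
We say that $v\in BV_{\rm loc}(\R^n;[-1,1])$ belongs to $\SC_n=\SC_n(s,\Lambda)$ if
\begin{equation}\label{apriori}
\sup_{x\in\R^n,\ r\le1}r^{1-n}|Dv|(B_r(x))<\infty
\end{equation}
and, for every $e\in\R^n$ and every compactly supported Lipschitz function $\eta$,
\begin{equation}\label{class}
\iint\frac{\eta(x)^2}{|x-y|^{n+s}}\,d\mu_e^-(x)\,d\mu_e^+(y)\le\frac\Lambda2\iint\frac{\big(\eta(x)-\eta(y)\big)^2}{|x-y|^{n+s}}\,d\mu_e^-(x)\,d\mu_e^-(y).
\end{equation}
By \eqref{apriori} these measures have no atoms, so the diagonal plays no role. The class is invariant under translations, rotations, dilations and $v\mapsto-v$. It does not refer to $\KK$ or to $f$.

\begin{lemma}\label{member}
Every stable solution with $|u|\le1$ belongs to $\SC_n$. Every bounded solution with $\partial_eu>0$ for some $e$ is stable.
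\end{lemma}

\begin{proof}
Condition \eqref{apriori} holds because $\nabla u$ is bounded. Let $w=\partial_eu$, and use a prime to denote evaluation at $y$ instead of $x$. Multiplying \eqref{lin} by $-w_-\eta^2$ and using $w_+w_-=0$, we get
\[
\int f'(u)w_-^2\eta^2=\frac12\iint(w_--w_-')(w_-\eta^2-w_-'\eta'^2)\,\KK+\iint w_-w_+'\,\eta^2\,\KK .
\]
We insert this in \eqref{stable} with $\varphi=w_-\eta$. Since
\[
(w_-\eta-w_-'\eta')^2-(w_--w_-')(w_-\eta^2-w_-'\eta'^2)=w_-w_-'(\eta-\eta')^2,
\]
we obtain $\iint w_-w_+'\eta^2\KK\le\frac12\iint w_-w_-'(\eta-\eta')^2\KK$. By \eqref{H1}, this implies \eqref{class}.

If $w>0$, we multiply \eqref{lin} by $\varphi^2/w$. Then \eqref{stable} follows from the elementary inequality $(w-w')(\varphi^2/w-\varphi'^2/w')\le(\varphi-\varphi')^2$.
\end{proof}

For $v\in\SC_n$ we set
\begin{align*}
\FF_e(B)&:=\iint_{B\times B}\frac{d\mu_e^-(x)\,d\mu_e^+(y)}{|x-y|^{n+s}},\qquad\qquad a_e(r):=r^{1-n}\mu_e^+(B_r),\\
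X_e(r)&:=r^{1+s}\sup_{x\in B_r}\int\frac{\min\{1,|x-y|^2/r^2\}}{|x-y|^{n+s}}\,d\mu_e^-(y).
\end{align*}
Let $\eta_r(x):=\min\{1,(2-2|x|/r)_+\}$. It equals $1$ in $B_{r/2}$ and vanishes outside $B_r$. With $\eta=\eta_r$, the integrand on the right of \eqref{class} vanishes unless $x$ or $y$ lies in $B_r$. Hence
\begin{equation}\label{cacc}
\FF_e(B_{r/2})\le4\Lambda\,r^{-1-s}X_e(r)\,\mu_e^-(B_r).
\end{equation}
In the opposite direction, for every bounded Borel set $B$,
\begin{equation}\label{gain}
\mu_e^+(B)\,\mu_e^-(B)\le({\rm diam}\,B)^{n+s}\FF_e(B).
\end{equation}
Finally, if $|e|=1$ and $Q$ is a ball or a half-open cube of diameter $h$, then $|\partial_ev(Q)|\le C(n)h^{n-1}$, because $|v|\le1$. Therefore
\begin{equation}\label{split}
|\partial_ev|(Q)\le C(n)h^{n-1}+2\big(h^{n+s}\FF_e(Q)\big)^{1/2}.
\end{equation}

\subsection{$BV$ estimate and compactness}

\begin{lemma}\label{BV}
Let $v\in\SC_n$. Then
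\[
\Theta:=\sup_{x\in\R^n,\ r>0}r^{1-n}|Dv|(B_r(x))\le C.
\]
Moreover, for $|e|=1$ we have $X_e(r)\le C$ and
\begin{equation}\label{upper}
\FF_e(B_r(x))\le Cr^{-1-s}|Dv|(B_{2r}(x))\le Cr^{n-2-s}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $R$, and let $A$ be the supremum defining $\Theta$, restricted to $r\le R$. It is finite by \eqref{apriori} and a covering argument. Take a ball of radius at most $R$ and rescale it to $B_1$. The rescaled function satisfies $|Dv|(B_\rho(z))\le A\rho^{n-1}$ for $\rho\le1$, and $|Dv|(B_\rho(z))\le CA\rho^n$ for $\rho\ge1$. Since $s\in(0,1)$, a dyadic decomposition gives $X_e(4)\le CA$. Then $\FF_e(B_2)\le CA^2$ by \eqref{cacc}.

Cover $B_1$ by at most $Ch^{-n}$ disjoint cubes of diameter $h<1$, all contained in $B_2$. Summing \eqref{split} and using the Cauchy--Schwarz inequality,
\[
|\partial_ev|(B_1)\le Ch^{-1}+C\big(h^{-n}h^{n+s}\FF_e(B_2)\big)^{1/2}\le Ch^{-1}+Ch^{s/2}A .
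\]
We add these bounds over the coordinate directions and take the supremum over the balls. This gives $A\le Ch^{-1}+Ch^{s/2}A$, so $A\le C$ once $h$ is small. The constant does not depend on $R$. The bound for $X_e$ follows by a dyadic decomposition, and \eqref{upper} then follows from \eqref{cacc}.
\end{proof}

Splitting the integral at $|x-y|=\rho$ and $|x-y|=1/\rho$, we also obtain
\begin{equation}\label{Xsmall}
X_e(1)\le C|e|\rho^{1-s}+\rho^{-n-s}\mu_e^-(B_{2/\rho})\qquad\text{for all }\rho\in(0,1).
\end{equation}

\begin{lemma}\label{compact}
Every sequence $v_m\in\SC_n$ has a subsequence converging in $L^1_{\rm loc}$ to some $v\in\SC_n$. Along it, for every $e$, the measures $(\partial_ev_m)_\pm$ converge weakly to $(\partial_ev)_\pm$. The quantity $\FF_e(B)$ is lower semicontinuous for every open ball $B$.
\end{lemma}

\begin{proof}
Lemma \ref{BV} gives a convergent subsequence, whose limit satisfies \eqref{apriori}. Fix $e$. Any pair of subsequential weak limits of $(\partial_ev_m)_\pm$ has the form $(\partial_ev)_\pm+\sigma$, with the same measure $\sigma\ge0$. Give the kernel $|x-y|^{-n-s}$ the value $+\infty$ on the diagonal. By \eqref{upper} and lower semicontinuity,
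\[
\iint_{B_{2R}\times B_{2R}}|x-y|^{-n-s}\,d\sigma\,d\sigma<\infty\qquad\text{for all }R.
\]
Covering $B_R$ by disjoint cubes $Q$ of small diameter $h$, we find
\[
\sigma(B_R)^2\le C_Rh^{-n}\sum_Q\sigma(Q)^2\le C_Rh^s.
\]
Hence $\sigma=0$, which proves the weak convergence.

The left-hand side of \eqref{class} and $\FF_e(B)$ are then lower semicontinuous. The right-hand side of \eqref{class} converges. Indeed, its integrand is continuous off the diagonal, and by Lemma \ref{BV} the pairs with $|x-y|\notin[\rho,1/\rho]$ contribute $O(\rho^{1-s})$ uniformly in $m$.
\end{proof}

\subsection{Functions of fewer variables}

\begin{lemma}\label{sign}
Let $\Omega$ be a ball or $\R^n$, and let $v\in BV_{\rm loc}(\Omega)$. If $\partial_ev$ has a sign in $\Omega$ for a dense set of directions $e$, then $v$ coincides in $\Omega$ with a planar function.
\end{lemma}

\begin{proof}
The set $\Gamma=\{e:\partial_ev\ge0\text{ in }\Omega\}$ is a closed convex cone, and $\Gamma\cup(-\Gamma)=\R^n$. If $\Gamma=\R^n$, then $v$ is constant. Otherwise $\Gamma\subset\{e\cdot\omega\ge0\}$ for some unit vector $\omega$. A vector with $e\cdot\omega>0$ is not in $-\Gamma$, so it is in $\Gamma$. Thus $\Gamma=\{e\cdot\omega\ge0\}$, and $\partial_ev=0$ for $e\perp\omega$.
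\end{proof}

\begin{lemma}\label{reduce}
Every $v\in\SC_2$ is planar. If $n\ge3$ and $v\in\SC_n(s,\Lambda)$ is independent of $x_n$, then $v\in\SC_{n-1}(s,\Lambda)$ as a function of $x'\in\R^{n-1}$.
\end{lemma}

\begin{proof}
For $n=2$, letting $r\to\infty$ in \eqref{upper} gives $\FF_e\equiv0$. By \eqref{gain} every $\partial_ev$ has a sign, and Lemma \ref{sign} applies.

For the second claim, use $\eta(x')\zeta_T(x_n)$ in \eqref{class}, where $\zeta_T=\zeta(\cdot/T)$, $\zeta\in C_c^1(-1,1)$ and $\int\zeta^2=1$. For $\eps>0$, the numerator on the right is at most
\[
(1+\eps)\big(\eta(x')-\eta(y')\big)^2\zeta_T(y_n)^2+C_\eps\,\eta(x')^2\big(\zeta_T(x_n)-\zeta_T(y_n)\big)^2.
\]
By Lemma \ref{BV}, the second term contributes $O(T^{-s})$. In the first term and on the left-hand side we integrate in $x_n$ and $y_n$, using
\[
\int_\R(|z'|^2+t^2)^{-\frac{n+s}2}\,dt=c_{n,s}|z'|^{-(n-1)-s}.
\]
We divide by $c_{n,s}T$, let $T\to\infty$ and then $\eps\to0$. This gives \eqref{class} in $\R^{n-1}$ with the same $\Lambda$. Condition \eqref{apriori} is clearly inherited.
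\end{proof}

\section{Blow-downs and nondegeneracy of the interface}\label{S3}

\subsection{Limits of stable solutions}

\begin{lemma}\label{blow}
Let $u$ be a stable solution with $|u|\le1$. Every blow-down $v$ of $u$ belongs to $\SC_n$ and satisfies $f(v)=0$ and $f'(v)\le0$ a.e. Under \eqref{H2} we have $v=\pm1$ a.e., and
\begin{equation}\label{two}
\lim_{r\to\infty}\ \sup_{x\in\R^n}\,(1-u^2)_{B_r(x)}=0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $u_m=u(x_m+R_m\cdot)$ is a stable solution of $L_mu_m=R_m^sf(u_m)$, where $L_m$ satisfies \eqref{H1} with the same constants. Thus, for $\varphi\in C_c^\infty(\R^n)$,
\[
\Big|\int f(u_m)\varphi\Big|=R_m^{-s}\Big|\int u_mL_m\varphi\Big|\le C_\varphi R_m^{-s},\qquad \int f'(u_m)\varphi^2\le C_\varphi R_m^{-s}.
\]
All the claims follow from Lemmas \ref{member} and \ref{compact}.
\end{proof}

\begin{lemma}\label{layer}
Assume \eqref{H2}, and let $u$ be a nonconstant stable solution with $|u|\le1$. Then a sequence of translates of $u$ converges locally uniformly to a planar function with limits $-1$ and $1$. In particular, for every $\tau\in(-1,1)$ there are balls of any given radius on which $u>\tau$, and others on which $u<\tau$.
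\end{lemma}

\begin{proof}
In this proof the constants may depend on $u$, $L$ and $f$. Choose $\kappa>0$ such that $f'(t)\le-\kappa$ for $1-\kappa\le|t|\le1$, and put
\[
T:=\{|u|<1-\kappa\},\qquad \bar\FF(B):=\int_{S^{n-1}}\FF_e(B)\,de,\qquad S(R):=\sup_x\int_{B_R(x)}|\nabla u|.
\]
Note that $0<S(R)<\infty$.

\emph{Step 1.} We show that there is no $M$ such that $\bar\FF(B_M(x))\ge1/M$ for all $x\in T$. Suppose that there is one, and let $R\ge M$. Take a maximal disjoint family of balls $B_M(x_i)$ with $x_i\in T\cap B_{2R}$. It has at most $M\bar\FF(B_{3R})$ elements, and the doubled balls cover $T\cap B_{2R}$. Since $\nabla u$ is bounded, \eqref{upper} gives
\begin{equation}\label{inT}
\int_{T\cap B_{2R}}|\nabla u|\le C\bar\FF(B_{3R})\le CR^{-1-s}S(R).
\end{equation}
Each point is a contact point from below between $|\nabla u|$ and some $\partial_eu$ with $|e|=1$. So \eqref{lin} gives $L|\nabla u|\le f'(u)|\nabla u|$. We test this with $\eta_{2R}$, which satisfies $|L\eta_{2R}(x)|\le CR^{-s}(1+|x|/R)^{-n-s}$, and get
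\[
\kappa\int_{B_R}|\nabla u|\le C\int_{T\cap B_{2R}}|\nabla u|+\int|\nabla u|\,|L\eta_{2R}|\le CR^{-s}S(R).
\]
The same holds around any center. Hence $S(R)\le CR^{-s}S(R)$, which is false for large $R$.

\emph{Step 2.} By Step 1 there are $x_m\in T$ with $\bar\FF(B_m(x_m))\le1/m$. A subsequence of $u(x_m+\cdot)$ converges in $C^1_{\rm loc}$ to a stable solution $u_\infty$ with $|u_\infty(0)|<1$. By Lemma \ref{compact} and Fatou's lemma, $\FF_e\equiv0$ for $u_\infty$ and a.e.\ $e$. So $u_\infty$ is planar, by Lemma \ref{sign}. Its two limits at infinity belong to $\{-1,1\}$ by Lemma \ref{blow}. They are different because $|u_\infty(0)|<1$.
\end{proof}

\subsection{Chains of balls}
We call $v$ \emph{nondegenerate} if
\[
\liminf_{R\to\infty}R^{1-n}|Dv|(B_R)>0.
\]
In the absence of a monotonicity formula, we obtain this property by following chains of balls of increasing size.

\begin{lemma}\label{chain}
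Let $v\in BV_{\rm loc}(\R^n)$, $\tau\in\R$ and $\sigma,M,r_0>0$. Assume the following, for both choices of the sign.
\begin{itemize}
\item[(a)] Some ball $B$ of radius $r_0$ satisfies $\pm((v)_B-\tau)\ge0$.
\item[(b)] If $r\ge r_0$ and $\pm((v)_{B_r(q)}-\tau)\ge0$, then $\pm((v)_{B_{2r}(q')}-\tau)\ge\sigma$ for some $q'$ with $|q'-q|\le Mr$.
\end{itemize}
Then $\liminf_{R\to\infty}R^{1-n}|Dv|(B_R)\ge c(n,M)\,\sigma$, with $c(n,M)>0$.
\end{lemma}

\begin{proof}
By iteration, for $j\ge1$ there are balls $B_{2^jr_0}(q_j^\pm)$ with $|q_j^\pm-q_0^\pm|\le M2^jr_0$, on which the means of $v$ differ by at least $2\sigma$. For large $R$, choose $j$ with $(M+2)2^jr_0\le R<2(M+2)2^jr_0$. Both balls lie in $B_R$, and the Poincar\'e inequality in $B_R$ gives the claim.
\end{proof}

For $1\le k\le n-2$, we consider the following property of a function $v\in\SC_n$:
\begin{equation}\tag{P$_k$}\label{Pk}
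\text{every blow-down of $v$ that is invariant along a $k$-dimensional subspace is planar.}
\end{equation}
By Lemmas \ref{compact} and \ref{reduce}, it always holds for $k=n-2$.

\begin{lemma}\label{nondeg}
Let $u$ be a solution with $|u|\le1$ that satisfies \eqref{Pk}, and let $\partial_{w_l}u>0$ for linearly independent $w_1,\dots,w_k$. Suppose that, for some $\tau$ with $f(\tau)\ne0$, there are arbitrarily large balls on which $u>\tau$, and arbitrarily large balls on which $u<\tau$. Then $u$ is nondegenerate.
\end{lemma}

\begin{proof}
Rotate so that $e_n$ is a positive multiple of $w_1+\dots+w_k$. Then
\begin{equation}\label{dom}
0<\partial_{w_l}u\le C'\partial_nu\qquad\text{for }l=1,\dots,k
\end{equation}
and some constant $C'$. Choose $\sigma>0$ such that $f\neq0$ in $(\tau-2\sigma,\tau+2\sigma)$. It suffices to verify (b) in Lemma \ref{chain} for some large $M=r_0$. We treat the sign $+$; for the other sign one slides downwards instead of upwards.

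If (b) fails for $M=r_0=m$ and every $m$, there are $v_m=u(q_m+r_m\cdot)$ with $r_m\ge m$ such that
\begin{equation}\label{fail}
(v_m)_{B_1}\ge\tau\qquad\text{and}\qquad (v_m)_{B_2(q)}<\tau+\sigma\quad\text{for all }|q|\le m.
\end{equation}
Let $\ell=m^{1/(2n)}$. The integral of $\partial_nv_m$ along any vertical line is at most $2$, so
\[
\int_0^{m/2}\int_{B_\ell(te_n)}\partial_nv_m\,dx\,dt\le C\ell^n=Cm^{1/2}.
\]
Choose $t_m\in[0,m/2]$ for which the inner integral is at most $Cm^{-1/2}$. A subsequence of $v_m(\cdot+t_me_n)$ converges to a blow-down $v$ with $\partial_nv=0$. By \eqref{dom}, $v$ is invariant along $w_1,\dots,w_k$, so it is planar.

By monotonicity $(v)_{B_1}\ge\tau$, and by Lemma \ref{blow} we have $|v-\tau|\ge2\sigma$ a.e. Hence $v\ge\tau+2\sigma$ on a set of positive measure and, being planar, on a half-space. Thus $(v)_{B_2(q)}\ge\tau+2\sigma$ for some $q$. This contradicts \eqref{fail} for large $m$.
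\end{proof}

\section{Hole filling and dimension reduction}\label{S4}

The next criterion shows that a derivative has a sign once its negative part is relatively small on a positive proportion of the scales. Nothing is required at the other scales.

\begin{lemma}\label{fill}
For each $d\in(0,1]$ there is $\eps=\eps(d,n,s,\Lambda)>0$ with the following property. If $v\in\SC_n$, $e\in\R^n$, and the set
\[
\big\{j\in\mathbb N:\ X_e(2^j)<\eps\,a_e(2^j)\big\}
\]
has upper density at least $d$, then $\partial_ev\ge0$ in $\R^n$.
\end{lemma}

\begin{proof}
Multiplying \eqref{cacc} by $a_e(r)$ and using \eqref{gain}, we get
\[
a_e(r)\,\FF_e(B_{r/2})\le C_1X_e(r)\,\FF_e(B_r).
\]
Choose $\eps$ with $C_1\eps=2^{-2n/d}$. Then $\FF_e(B_{2^{j-1}})\le2^{-2n/d}\FF_e(B_{2^j})$ for $j$ in the given set. For all other $j$ we have $\FF_e(B_{2^{j-1}})\le\FF_e(B_{2^j})$.

Fix $j_0$. For infinitely many $N$, the set contains at least $dN/2$ indices in $(j_0,N]$. For these $N$, \eqref{upper} gives
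\[
\FF_e(B_{2^{j_0}})\le2^{-nN}\FF_e(B_{2^N})\le C|e|^2\,2^{-(2+s)N}.
\]
So $\FF_e\equiv0$, and by \eqref{gain} one of $\mu_e^\pm$ vanishes. Since $a_e(2^j)>0$ for some $j$, it is $\mu_e^-$ that vanishes.
\end{proof}

\begin{proposition}\label{main}
Let $v\in\SC_n$ be nondegenerate and satisfy \eqref{Pk}. If $\partial_ev\ge0$ for $k$ linearly independent vectors $e$, then $v$ is planar.
\end{proposition}

\begin{proof}
Let $\Gamma=\{e:\partial_ev\ge0\}$. It is a closed convex cone, and $\Gamma\ne\R^n$ because $v$ is not constant. If $\Gamma$ has empty interior, then $\partial\Gamma=\Gamma$. Otherwise $\partial\Gamma$ disconnects $\R^n$, so it spans at least a hyperplane. In both cases $\partial\Gamma$ contains linearly independent unit vectors $p_1,\dots,p_k$.

\emph{Step 1.} We claim that, for $p\in\partial\Gamma$ and $\theta>0$, the set $\{j:a_p(2^j)\ge\theta\}$ has density zero.

Suppose that its upper density is $d>0$. Since $\partial_pv\ge0$, for $|w|\le\kappa$ we have
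\[
\mu^-_{p+w}\le\kappa|Dv|\qquad\text{and}\qquad\mu^+_{p+w}\ge\mu_p^+-\kappa|Dv|.
\]
By Lemma \ref{BV}, it follows that $X_{p+w}(2^j)\le C\kappa$ and $a_{p+w}(2^j)\ge\theta-C\kappa$ on this set. For small $\kappa$, Lemma \ref{fill} gives $p+w\in\Gamma$ for all $|w|\le\kappa$. This is impossible, as $p\in\partial\Gamma$.

The sequences $a_{p_l}(2^j)$ are bounded, so by the claim their Ces\`aro means tend to zero. The same is then true for
\[
b_j:=\sum_{i\ge0}2^{-i}\sum_{l=1}^ka_{p_l}(2^{j+i}).
\]
Consequently $\{j:b_j\le\theta\}$ has density one for every $\theta>0$.

\emph{Step 2.} We show that every basis $w_1,\dots,w_n$ of $\R^n$ contains a vector of $\Gamma\cup(-\Gamma)$.

By nondegeneracy there is $c>0$ such that, for each large $j$, one of the $2n$ vectors $w=\pm w_i$ satisfies $a_w(2^j)\ge c$. Let $\eps$ be given by Lemma \ref{fill} with $d=1/(2n)$. We claim that there is $\theta>0$ such that, for each of these vectors,
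\begin{equation}\label{impl}
j\ge1/\theta,\quad b_j\le\theta,\quad a_w(2^j)\ge c\qquad\Longrightarrow\qquad X_w(2^j)<\eps c .
\end{equation}
If not, there are $w$ and $j_m\to\infty$ with $b_{j_m}\to0$, such that the functions $v_m=v(2^{j_m}\cdot)$ satisfy $a_w(1)\ge c$ and $X_w(1)\ge\eps c$. A subsequence converges to a blow-down $v_\infty$. Since $b_{j_m}\to0$, we have $\partial_{p_l}v_\infty=0$ in all of $\R^n$ for each $l$. By \eqref{Pk}, $v_\infty$ is planar, so $\partial_wv_\infty$ has a sign.

By Lemma \ref{compact}, $(\partial_wv_\infty)_+(\overline{B_1})\ge c$. Therefore $(\partial_wv_\infty)_-=0$, and $(\partial_wv_m)_-\rightharpoonup0$ by the same lemma. Now \eqref{Xsmall} shows that $X_w(1)\to0$ for $v_m$. This contradiction proves \eqref{impl}.

By Step 1, the hypotheses in \eqref{impl} hold, for some $w$, on a set of indices of density one. Hence they hold for a fixed $w$ on a set of upper density at least $1/(2n)$. Lemma \ref{fill} gives $w\in\Gamma$.

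\emph{Step 3.} By Step 2, the complement of $\Gamma\cup(-\Gamma)$ contains no basis, so it lies in a hyperplane. Lemma \ref{sign} shows that $v$ is planar.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

We prove Theorem \ref{T5}(i), of which Theorem \ref{T1} is the case $n=3$. After multiplying $u$ by a constant and modifying $f$ accordingly, we may assume that $|u|\le1$. By Lemma \ref{member}, $u$ is stable and belongs to $\SC_n$. Since $k=n-2$, property \eqref{Pk} holds. In view of Proposition \ref{main}, it is enough to check the hypothesis of Lemma \ref{nondeg}.

There is $\tau\in(\inf u,\sup u)$ with $f(\tau)\ne0$. Otherwise $Lu=0$, and \eqref{holder} applied to $u(R\,\cdot)$ would give $R^\alpha[u]_{C^\alpha}\le C$ for all $R$. Then $u$ would be constant.

Choose coordinates as in \eqref{dom}, and let
\[
u^\pm(x):=\lim_{t\to\pm\infty}u(x+te_n).
\]
The convergence is locally uniform, and $u^\pm\in\SC_n$ by Lemma \ref{compact}. By \eqref{dom}, $u^\pm$ are invariant along $n-2$ independent directions. They are therefore planar, by Lemma \ref{reduce}.

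As $\sup u^+=\sup u>\tau$, we have $u^+>\tau$ in a half-space. Hence $u>\tau$ on arbitrarily large balls. In the same way, using $u^-$, we find arbitrarily large balls on which $u<\tau$. So $u$ is nondegenerate by Lemma \ref{nondeg}, and planar by Proposition \ref{main}. \qed

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{S6}

In Subsections \ref{S61} and \ref{S62} we work in $\R^3$, and \emph{all constants are absolute}. In particular they do not depend on $s$ or $\Lambda$. For $v\in\SC_3$, let $\Theta$ be as in Lemma \ref{BV} and set
\[
\GG:=\sup\big\{r^{s-1}\FF_e(B_r(x)):\ x\in\R^3,\ r>0,\ |e|=1\big\}.
\]
Both quantities are finite, and they are invariant under translations and dilations of $v$.

\subsection{A logarithmic cutoff}\label{S61}

\begin{lemma}\label{log}
Let $v\in\SC_3$ and $|e|=1$. Let $\JJ$ be a set of $J$ integers, with least element $j_-$ and largest element $j_+$. Then
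\begin{equation}\label{log1}
\FF_e(B_{2^{j_--1}})\le\frac{C\Lambda\Theta}{(1-s)J^2}\sum_{j\in\JJ}2^{j(1-s)}a_{-e}(2^j)
\end{equation}
and
\begin{equation}\label{log2}
\sum_{j\in\JJ}2^{j(1-s)}a_e(2^j)\,a_{-e}(2^j)\le C\FF_e(B_{2^{j_+}}).
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{class} with $\eta=J^{-1}\sum_{j\in\JJ}\eta_{2^j}$, which equals $1$ in $B_{2^{j_--1}}$. By symmetry we may integrate only over $|x|\le|y|$ on the right-hand side. The difference $d_j:=\eta_{2^j}(x)-\eta_{2^j}(y)$ then vanishes unless $|x|<2^j<2|y|$. So the Cauchy--Schwarz inequality gives
\[
\Big(\sum_{j\in\JJ}d_j\Big)^2\le\sum_{2^j<2|y|}\Big(\frac{2^j}{|y|}\Big)^{1/2}\ \sum_{j\in\JJ}d_j^2\Big(\frac{|y|}{2^j}\Big)^{1/2}\le C\sum_{j\in\JJ}d_j^2\Big(1+\frac{|x-y|}{2^j}\Big)^{1/2}.
\]
Also, $d_j^2\le4\min\{1,|x-y|^2/4^j\}$. Since $\mu_e^-(B_\rho(x))\le\Theta\rho^2$, a dyadic decomposition yields, for every $r>0$,
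\[
\int\min\Big\{1,\frac{|x-y|^2}{r^2}\Big\}\Big(1+\frac{|x-y|}r\Big)^{1/2}\frac{d\mu_e^-(y)}{|x-y|^{3+s}}\le\frac{C\Theta}{1-s}\,r^{-1-s}.
\]
We take $r=2^j$ and integrate over $x\in B_{2^j}$, recalling that $\mu_e^-(B_{2^j})=4^ja_{-e}(2^j)$. This proves \eqref{log1}.

The left-hand side of \eqref{log2} equals $\sum_j2^{-j(3+s)}\mu_e^+(B_{2^j})\mu_e^-(B_{2^j})$. Thus \eqref{log2} follows from
\[
\sum_{2^j\ge\max\{|x|,|y|\}}2^{-j(3+s)}\le C|x-y|^{-3-s}. \qedhere
\]
\end{proof}

\begin{lemma}\label{universal}
If $\Lambda^2(1-s)$ is smaller than an absolute constant, then every $v\in\SC_3$ satisfies
\[
\Theta\le C\qquad\text{and}\qquad\GG\le C\Lambda^2(1-s).
\]
\end{lemma}

\begin{proof}
Let $J=\lceil1/(1-s)\rceil$, so that $2^{j(1-s)}\le16$ for $j\le2J$. Fix a unit vector $e$. Replacing $e$ by $-e$ does not change $\FF_e$. So we may assume that $a_{-e}(2^j)\le a_e(2^j)$ for all $j$ in a set $\JJ\subset\{1,\dots,2J\}$ with $J$ elements. By \eqref{log1}, the Cauchy--Schwarz inequality and \eqref{log2},
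\[
\FF_e(B_1)\le\frac{C\Lambda\Theta}{(1-s)J^{3/2}}\Big(\sum_{j\in\JJ}a_e(2^j)a_{-e}(2^j)\Big)^{1/2}\le C\Lambda\Theta(1-s)^{1/2}\,\GG^{1/2}.
\]
This applies to all translations and dilations of $v$. Since $\GG$ is finite, we deduce that
\[
\GG\le C\Lambda^2(1-s)\Theta^2.
\]
On the other hand, \eqref{split} gives $\Theta\le C+C\GG^{1/2}$. The two inequalities imply the claim.
\end{proof}

\subsection{A Liouville theorem in $\SC_3$}\label{S62}

\begin{lemma}\label{double}
There is an absolute constant $\delta_0>0$ with the following property. Let $v\in BV(B_4;[-1,1])$ satisfy $(v)_{B_1}\ge0$, $(1-v^2)_{B_4}\le\delta_0$ and
\[
\min\{\mu_e^+(B_4),\mu_e^-(B_4)\}\le\delta_0\qquad\text{for all }e\in S^2.
\]
Then $(v)_{B_2(q)}\ge1/2$ for some $|q|\le2$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples with $\delta_0\to0$. It is bounded in $BV(B_4)$, because $|\partial_ev(B_4)|\le C$. A subsequence converges in $L^1(B_4)$ to a function $v$ with values $\pm1$, all of whose directional derivatives have a sign. By Lemma \ref{sign}, $v$ is planar in $B_4$. Since $(v)_{B_1}\ge0$, we have $v=1$ in $B_4\cap\{\omega\cdot x>0\}$ for some unit vector $\omega$. Then $(v)_{B_2(2\omega)}=1$, a contradiction.
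\end{proof}

\begin{proposition}\label{liou}
Assume \eqref{small}, with $c_0$ a sufficiently small absolute constant. Let $v\in\SC_3$, and suppose that, for some $r_0>0$:
\begin{itemize}
\item[(a)] $(1-v^2)_B\le\delta_0$ for every ball $B$ of radius at least $r_0$;
\item[(b)] there are balls $B^\pm$ of radius $r_0$ with $\pm(v)_{B^\pm}\ge0$.
\end{itemize}
Then $v$ is planar.
\end{proposition}

\begin{proof}
\emph{Step 1.} We first prove nondegeneracy, with an absolute constant. By \eqref{gain} and Lemma \ref{universal}, every translation and dilation of $v$ satisfies
\[
\min\{\mu_e^+(B_4),\mu_e^-(B_4)\}\le C\GG^{1/2}\le Cc_0^{1/2}\le\delta_0
\]
if $c_0$ is small. So Lemma \ref{double} applies to $v$ and to $-v$ at all scales $r\ge r_0$. By Lemma \ref{chain}, with $\tau=0$, $\sigma=1/2$ and $M=2$, we obtain $|Dv|(B_R)\ge cR^2$ for all large $R$.

It follows that, for each large $j$, one of the six vectors $e=\pm e_i$ satisfies $a_e(2^j)\ge c_1$, where $c_1>0$ is absolute. Fix $e$ among them such that
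\[
A:=\{j\in\mathbb N:\ a_e(2^j)\ge c_1\}
\]
has upper density at least $1/6$.

\emph{Step 2.} We show that $\partial_ev\ge0$. Let $\JJ\subset A$ have $J$ elements. By \eqref{log1}, \eqref{log2} and the bound $\Theta\le C$,
\[
\FF_e(B_{2^{j_--1}})\le\frac{C_2\Lambda}{(1-s)J^2}\,\FF_e(B_{2^{j_+}}).
\]
Take $J=\big\lceil\sqrt{2C_2\Lambda/(1-s)}\,\big\rceil$, so that the factor is at most $1/2$.

Fix $j_0$, and split $A\cap(j_0,\infty)$ into consecutive blocks of $J$ elements. For infinitely many $N$, at least $N/(7J)$ blocks lie in $(j_0,N]$. Applying the last inequality to each of them, we find
\[
\FF_e(B_{2^{j_0}})\le2^{-N/(7J)}\FF_e(B_{2^N})\le\GG\,2^{N\left(1-s-\frac1{7J}\right)}.
\]
Now
\[
J(1-s)\le\sqrt{2C_2\Lambda(1-s)}+(1-s)\le\sqrt{2C_2c_0}+c_0<\frac17
\]
if $c_0$ is small. Letting $N\to\infty$ gives $\FF_e\equiv0$. Since $\mu_e^+\ne0$, we conclude that $\partial_ev\ge0$.

\emph{Step 3.} The function $v$ is nondegenerate and monotone in one direction. In $\R^3$ it also satisfies \eqref{Pk} with $k=1$. By Proposition \ref{main}, it is planar.
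\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u$ be nonconstant. It belongs to $\SC_3$ by Lemma \ref{member}. For large $r_0$, hypothesis (a) of Proposition \ref{liou} holds by \eqref{two}, and hypothesis (b) holds by Lemma \ref{layer}. Hence $u$ is planar.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T3} and \ref{T5}(ii)]
Theorem \ref{T3} is the case $n=4$ of Theorem \ref{T5}(ii). By Lemma \ref{member}, $u$ is stable and belongs to $\SC_n$.

We check \eqref{Pk} for $k=n-3$. Let $v$ be a nonconstant blow-down of $u$ that is invariant along an $(n-3)$-dimensional subspace. By Lemmas \ref{blow} and \ref{reduce}, it is an element of $\SC_3(s,\Lambda)$ with values $\pm1$. Hypothesis (a) of Proposition \ref{liou} holds for every $r_0$. Hypothesis (b) holds for small $r_0$, with balls centered at Lebesgue points of the two phases. So $v$ is planar.

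By Lemma \ref{layer}, the hypothesis of Lemma \ref{nondeg} is satisfied for any $\tau\in(-1,1)$ with $f(\tau)\neq0$. Thus $u$ is nondegenerate, and Proposition \ref{main} shows that it is planar.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
By John's theorem there is an invertible linear map $A$ with $B_1\subset A^{-1}K\subset B_{\sqrt n}$. The function $u(Ax)$ solves \eqref{EQ} with the kernel $|\det A|\,\|y\|_{A^{-1}K}^{-n-s}$. For $n\le4$, this kernel satisfies \eqref{H1} with $\Lambda=n^{(n+s)/2}\le32$. The change of variables preserves stability, monotonicity in some direction and the property of being $1$D. We can therefore take $s_*=1-c_0/1024$.
\end{proof}

\end{document}
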